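\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\h}{\mathfrak{h}}

\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{The Hohenberg--Kohn theorem for form-bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state density of $N$ interacting electrons in $\R^3$ is shown to determine the external potential, up to a constant, among all functions whose absolute value is infinitesimally form-bounded with respect to the Laplacian. This class contains Lieb's class $L^{3/2}+L^\infty$ and the whole Kato class, and it requires no local integrability beyond $L^1$. The proof uses unique continuation for the density instead of the wave function. It rests on a Birman--Schwinger bound with Carleman weights for $-\Delta+z$, uniform in $z>0$.
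\end{abstract}

\maketitle

\subsection*{Introduction and main result}

Density functional theory describes a system of electrons by its one-particle density instead of its wave function. It is based on a theorem of Hohenberg and Kohn \cite{HoKo}, according to which the ground state density determines the external potential. Their argument takes a few lines, but its last step divides by the wave function, and justifying this step is a problem in unique continuation. The mathematical framework of the theory is due to Lieb \cite{Li}.

The operators in question are
\begin{equation*}
H_v=\sum_{j=1}^N\big(-\Delta_j+v(x_j)\big)+\sum_{1\le i<j\le N} w(x_i-x_j)\,,\qquad x_j\in\R^3\,,
\end{equation*}
where the interaction $w$ is fixed, the main example being $w(x)=|x|^{-1}$. The problem is to find the class of potentials $v$ in which the theorem holds. Lieb works with $v\in L^{3/2}+L^\infty$ and points out that the necessary unique continuation property was not known there. The theorem of Jerison and Kenig \cite{JeKe}, applied in $\R^{3N}$, asks for $v\in L^{3N/2}_{\rm loc}$, which becomes more restrictive as $N$ grows. Potentials of Coulomb type were treated in \cite{Zh}. Lammert \cite{La} studied Kato class potentials and proved uniqueness under additional hypotheses on the density or on the potential. The best unconditional result that we know in the literature is Garrigue's \cite{Ga1,Ga2}, for $v,w\in L^p_{\rm loc}$ with $p>2$. Much more is known for a single particle. Unique continuation in $\R^3$ holds in the Kato class \cite{Sa}, as conjectured in \cite{Si}, and for form-bounded potentials \cite{KiSh}.

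We prove that the Hohenberg--Kohn theorem holds in this last generality for every $N$. Let $\F$ be the space of real functions $v\in L^1_{\rm loc}(\R^3)$ such that for every $\beta>0$ there is a $C_\beta$ with
\begin{equation}\label{eq:form}
\int_{\R^3}|v||f|^2\,dx\le\beta\int_{\R^3}|\nabla f|^2\,dx+C_\beta\int_{\R^3}|f|^2\,dx\,,\qquad f\in H^1(\R^3)\,.
\end{equation}
To include confining potentials, we call $v$ \emph{admissible} if $v_-\in\F$ and $1_Bv\in\F$ for every ball $B$. Throughout, $N\ge2$ and $w\in L^2(\R^3)+L^\infty(\R^3)$ is real and even. For admissible $v$ the operator $H_v$ is defined in $L^2(\R^{3N};\C^{2^N})$ by its closed, semibounded quadratic form, whose domain consists of the $\Psi\in H^1$ with $\sum_j\int v_+(x_j)|\Psi|^2<\infty$. A \emph{ground state} is a minimizer of this form among normalized antisymmetric functions. It is an eigenfunction of $H_v$. The density of a function $\Psi$ is
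$$
\rho_\Psi(x)=N\int_{\R^{3N-3}}|\Psi(x,y)|^2\,dy\,.
$$

\begin{theorem}\label{main}
Let $v_1$ and $v_2$ be admissible. If $H_{v_1}$ and $H_{v_2}$ have ground states with the same density, then $v_1-v_2$ is almost everywhere equal to a constant.
\end{theorem}

Along the way we obtain a property of the density which holds for excited states too.

\begin{theorem}\label{density}
Let $v$ be admissible and let $\Psi\neq0$ be an eigenfunction of $H_v$. Then $\rho_\Psi>0$ almost everywhere.
\end{theorem}

The space $\F$ is maximal in the following sense. Suppose that a vector space of potentials contains $|v|$ along with $v$, and that $-\Delta+v$ is bounded from below for each of its elements. Then it is contained in $\F$, since \eqref{eq:form} says precisely that $-\Delta-\beta^{-1}|v|$ is bounded from below. In particular, $\F$ contains $L^{3/2}+L^\infty$, the Rollnik class and the Kato class. It also contains every integrable function of one coordinate. Thus there are potentials in $\F$ which do not belong to $L^p(B)$ for any $p>1$ and any ball $B$. No condition of Lebesgue or Morrey type covers these, even after a closed singular set has been removed.

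\medskip

The usual route to Theorem \ref{main} is to show that $\Psi\ne0$ almost everywhere in $\R^{3N}$. We neither prove nor use this. Instead we regard $\Psi$ as a function of $x_1\in\R^3$ with values in the Hilbert space of the other particles. All terms of $H_v$ not involving $x_1$ form a self-adjoint operator $K$, which commutes with $v(x_1)$ and with every weight depending on $x_1$. Diagonalizing $K$ leaves the three-dimensional operators $-\Delta+v+z$. The coupling between the first particle and the others is then treated as a perturbation. This is where we need $w\in L^2+L^\infty$, and our proof does not cover arbitrary $w\in\F$. The idea of deriving uniqueness from a property of the density appears in \cite{La}.

The advantage of three dimensions is that a Birman--Schwinger operator can be estimated by comparing its kernel pointwise with $|x-y|^{-1}$. This device is used for the resolvent in \cite{Ka,Fr} and for Carleman weights at $z=0$ in \cite{Sa,KiSh}. We need it uniformly in both the weight and $z$. We obtain it on thin spherical shells and join the shells by an $L^2$ estimate, a scheme that we take from Koch and Tataru \cite{KoTa1}.


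\subsection*{Proofs}

Both theorems follow from a unique continuation theorem for vector-valued functions. Here $\h$ is a separable Hilbert space with norm $\|\cdot\|$.

\begin{theorem}\label{ucp}
Let $\Omega\subset\R^3$ be open and connected, let $1_Bv\in\F$ for every closed ball $B\subset\Omega$, and let $K\ge1$ be self-adjoint in $\h$. Assume that $u\in H^1_{\rm loc}(\Omega;\h)$, that $K^{1/2}u,\,g\in L^2_{\rm loc}(\Omega;\h)$, and that
\begin{equation}\label{eq:abstract}
(-\Delta+v+K)u=K^{3/8}g\,,\qquad \|g(x)\|\le C_0\|K^{3/8}u(x)\|\quad\text{a.e.}\,,
\end{equation}
where the equation is tested against $\varphi\otimes\chi$ with $\varphi\in C_c^\infty(\Omega)$ and $\chi\in\dom K^{1/2}$. If $u$ vanishes on a set of positive measure, then $u\equiv0$.
\end{theorem}

For $v\in L^p$ with $p<3/2$ this is false even if $\h=\C$; see \cite{KoTa2}. It is important for us that $K$ is arbitrary, because we shall take it to be a Dirichlet realization on a set which is merely measurable.

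We first explain how Theorem \ref{ucp} applies. Let $H_v\Psi=E\Psi$, and write $x=x_1$ and $y=(x_2,\dots,x_N)$. Suppose that $X\subset\R^3$ and $Y\subset\R^{3N-3}$ are measurable sets with
\begin{equation}\label{eq:split}
1_X(x)\Psi(x,y)=1_Y(y)\Psi(x,y)\quad\text{a.e.}
\end{equation}
We claim that $u(x)=1_X(x)\Psi(x,\cdot)$ satisfies the assumptions of Theorem \ref{ucp} in $\Omega=\R^3$.

Let $k$ be the quadratic form of the Hamiltonian of the particles $2,\dots,N$ plus a constant $c$, chosen so that $k[\chi]\ge\frac12\|\nabla\chi\|^2+\|\chi\|^2$. Let $Q_Y$ be the set of $\chi\in\dom k$ which vanish a.e.\ outside $Y$, and let $\h$ be its closure in $L^2(\R^{3N-3};\C^{2^N})$. The restriction of $k$ to $Q_Y$ is closed and defines an operator $K\ge1$ in $\h$. The embeddings $\h\subset L^2$ and $\dom K^{1/2}\subset H^1$ give, by interpolation, $\|\chi\|_{H^{3/4}}\le C\|K^{3/8}\chi\|$. Put $W_x(y)=\sum_{j\ge2}w(x-x_j)-E-c$. Using $H^{3/4}(\R^3)\subset L^4(\R^3)$ in each variable $x_j$, we find that, uniformly in $x$,
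\begin{equation}\label{eq:W}
\int|W_x||\chi|^2\,dy\le C_0\|K^{3/8}\chi\|^2\,.
\end{equation}

The left side of \eqref{eq:split} shows that $u(x)\in\dom k$ for a.e.\ $x$ and that $\int k[u(x)]\,dx<\infty$. The right side shows that $u(x)\in Q_Y$ and that $u\in H^1(\R^3;\h)$ with $\nabla u=1_Y\nabla_x\Psi$. Now test $H_v\Psi=E\Psi$ against $\varphi\otimes\chi$ with $\chi\in Q_Y$. In the terms without $y$-derivatives we may replace $\Psi$ by $u$, since $\chi=1_Y\chi$. Also $k[\chi,\Psi(x,\cdot)]=k[\chi,u(x)]$ for a.e.\ $x$. This is trivial for $x\in X$. For $x\notin X$ both sides are zero, because $\Psi(x,\cdot)$ vanishes a.e.\ on $Y$, and the gradient of an $H^1$ function vanishes a.e.\ on its zero set. Finally, by \eqref{eq:W}, the identity $\langle K^{3/8}\chi,g(x)\rangle=-\int W_x\,\overline\chi\cdot u(x)\,dy$ defines $g(x)\in\h$ with $\|g(x)\|\le C_0\|K^{3/8}u(x)\|$. This proves \eqref{eq:abstract} and the claim.

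Taking $X=\R^3$ and $Y=\R^{3N-3}$ gives Theorem \ref{density}.

For Theorem \ref{main}, let $\Psi_1,\Psi_2$ be ground states with energies $E_1,E_2$ and common density $\rho$. Since $\int(|v_1|+|v_2|)\rho<\infty$, each of them lies in both form domains. As in \cite{HoKo}, the variational principle gives
$$
E_2\le E_1+\int(v_2-v_1)\rho\,dx\,,\qquad E_1\le E_2+\int(v_1-v_2)\rho\,dx\,.
$$
Both must be equalities, so $\Psi=\Psi_1$ is also a ground state of $H_{v_2}$. Subtracting the two eigenvalue equations, we obtain
$$
\sum_{j=1}^Nh(x_j)\,\Psi=0\quad\text{a.e.}\,,\qquad h=v_1-v_2-(E_1-E_2)/N\,.
$$
Hence \eqref{eq:split} holds, for every $t\in\R$, with
$$
X=\{x:\ h(x)>t\}\,,\qquad Y=\{y:\ h(x_2)+\dots+h(x_N)<-t\}\,.
$$
If the complement of $X$ has positive measure, Theorem \ref{ucp} gives $1_X\Psi=0$, and then $X$ is a null set by Theorem \ref{density}. So for every $t$ one of the sets $\{h>t\}$ and $\{h\le t\}$ is null. This means that $h$ is constant, which proves Theorem \ref{main}.

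\medskip

Theorem \ref{ucp} in turn rests on the following inequality, whose proof occupies the last section.

\begin{lemma}\label{carleman}
There are absolute constants $C_1$ and $\tau_0$ with the following property. Let $V\ge0$ satisfy $\int V|f|^2\le\int|\nabla f|^2$ for all $f\in H^1(\R^3)$, let $z>0$, and put $U=V+z^{3/4}|x|^{-1/2}$. Then
\begin{equation}\label{eq:carleman}
\int_{\R^3}U|u|^2\,\frac{dx}{|x|^{2\tau}}\le C_1\int_{\R^3}U^{-1}\big|(-\Delta+z)u\big|^2\,\frac{dx}{|x|^{2\tau}}
\end{equation}
for all integers $\tau\ge\tau_0$ and all $u\in H^1(\R^3)$ with compact support in $\R^3\setminus\{0\}$ and $\Delta u\in L^1$.
\end{lemma}

To deduce Theorem \ref{ucp}, we use the spectral theorem to write $\h=L^2(\mathcal M,d\alpha)$, with $K$ acting as multiplication by $z(\alpha)\ge1$. For a.e.\ $\alpha$ the function $u_\alpha=u(\cdot)(\alpha)$ belongs to $H^1_{\rm loc}(\Omega)$ and solves
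\begin{equation}\label{eq:fibre}
(-\Delta+v+z)u_\alpha=z^{3/8}g_\alpha\,,\qquad z=z(\alpha)\,.
\end{equation}
Fix a point of $\Omega$, take it as the origin, and put $m(r)=\int_{B_r}\|u\|^2\,dx$. Choose $\beta\le1/2$ with $24C_1\beta^2\le1$. Then choose $R\le1$ so small that $\overline{B_{2R}}\subset\Omega$, that $6C_1C_0^2R\le1$, and that
$$
\int_{B_R}|v||f|^2\,dx\le\beta\int_{\R^3}|\nabla f|^2\,dx\,,\qquad f\in H^1(\R^3)\,.
$$
To achieve the last condition, cut $f$ off outside $B_{2R}$ and use \eqref{eq:form} with a constant $\beta'$. By Hardy's inequality, the left side is at most $C(\beta'+C_{\beta'}R^2)\int|\nabla f|^2$. The same $R$ can be used for all centers in a compact subset of $\Omega$.

We test \eqref{eq:fibre} against $\zeta^2\overline{u_\alpha}$, where $\zeta\in C_c^\infty(B_{3r})$ equals one on $B_{2r}$, and integrate over $\alpha$. Since $C_0z^{3/4}\le z+C_0^4$, this yields the Caccioppoli inequality
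\begin{equation}\label{eq:cacc}
\int_{B_{2r}}\|\nabla u\|^2\,dx\le Cr^{-2}m(3r)\,,\qquad r\le R/4\,.
\end{equation}
Sobolev's inequality for the function $\|u(\cdot)\|$ then gives
\begin{equation}\label{eq:sob}
\Big(\int_{B_{2r}}\|u\|^6\,dx\Big)^{1/3}\le Cr^{-2}m(3r)\,.
\end{equation}

Next, let $\zeta$ be supported in $\{r\le|x|\le R\}$ and equal to one on $\{2r\le|x|\le R/2\}$, with the usual bounds on its derivatives. We apply Lemma \ref{carleman} to $\zeta u_\alpha$ with $V=(2\beta)^{-1}1_{B_R}|v|+(8|x|^2)^{-1}$. By \eqref{eq:fibre},
$$
U^{-1}\big|(-\Delta+z)(\zeta u_\alpha)\big|^2\le12\beta^2V|\zeta u_\alpha|^2+3|x|^{1/2}|\zeta g_\alpha|^2+24|x|^2\big|2\nabla\zeta\cdot\nabla u_\alpha+u_\alpha\Delta\zeta\big|^2\,.
$$
We integrate over $\alpha$ and note that $|x|^{1/2}\|g\|^2\le C_0^2R\,|x|^{-1/2}\|K^{3/8}u\|^2$ in $B_R$. By the choice of $\beta$ and $R$, the first two terms contribute at most half of the integrated left side of \eqref{eq:carleman}, which is finite. After absorbing them and using \eqref{eq:cacc}, we are left with
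\begin{equation}\label{eq:key}
\int_{2r<|x|<R/2}\|u\|^2\,\frac{dx}{|x|^{2\tau+2}}\le C\,r^{-2\tau-2}\,m(3r)+C'\,(R/2)^{-2\tau}\,,
\end{equation}
where $C$ and $C'$ do not depend on $r\le R/4$ or $\tau$.

Say that $u$ vanishes to infinite order at the center if $m(r)=O(r^n)$ for all $n$. In that case we let $r\to0$ and then $\tau\to\infty$ in \eqref{eq:key}, and find that $u=0$ in $B_{R/2}$. As $R$ is locally uniform, the set of points where $u$ vanishes to infinite order is open and closed in $\Omega$. It remains to see that it is not empty, for which we follow \cite{FiGo}. At a density point of $Z=\{u=0\}$, H\"older's inequality and \eqref{eq:sob} give
$$
m(2r)\le C\,r^{-2}\,|B_{2r}\setminus Z|^{2/3}\,m(3r)=o(1)\,m(3r)\qquad\text{as }r\to0\,.
$$
Iterating this shows that $u$ vanishes to infinite order there. Theorem \ref{ucp} is proved.


\subsection*{Extension to mixed states and stronger singularities}

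A \emph{mixed ground state} is a finite or countable convex combination of projections onto ground states. Its density is the corresponding combination of densities. The next statement allows such states. It also allows, for instance, inverse square singularities with any coupling above the Hardy threshold.

\begin{theorem}\label{mixed}
Let $\Sigma\subset\R^3$ be a closed null set with connected complement. For $i=1,2$ let $v_i\in L^1_{\rm loc}(\R^3)$ be real, let $(v_i)_-$ satisfy \eqref{eq:form} for some $\beta<1$, and let $1_Bv_i\in\F$ for every closed ball $B$ disjoint from $\Sigma$. If $H_{v_1}$ and $H_{v_2}$ have mixed ground states with the same density, then $v_1-v_2$ is constant.
\end{theorem}

All ground states of $H_{v_i}$ have the same form norm, so the common density $\rho$ satisfies $\int|v_i|\rho<\infty$. The two variational inequalities above therefore hold and are again equalities. It follows that each ground state occurring in the first mixture is a ground state of $H_{v_2}$. The rest of the proof is unchanged, except that the factor $\frac12$ in the lower bound on $k$ becomes $(1-\beta)/2$ and that Theorem \ref{ucp} is applied in $\Omega=\R^3\setminus\Sigma$.


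\subsection*{Extension to lower bounds on the density}

Inequality \eqref{eq:key} also gives a quantitative form of Theorem \ref{density}, analogous to the one-body result of \cite{GaLi}.

\begin{theorem}
Let $\rho=\rho_\Psi$ be as in Theorem \ref{density}. For every ball $B$ there are $C,r_0,\delta>0$ such that
$$
\int_{B_{2r}(x)}\rho\le C\int_{B_r(x)}\rho\quad\text{for }x\in B,\ r\le r_0\,,\qquad\text{and}\qquad\int_B\rho^{-\delta}\,dx<\infty\,.
$$
\end{theorem}

We use \eqref{eq:key} with $u(x)=\Psi(x,\cdot)$. By Theorem \ref{density} and continuity, the integral of $\rho$ over $\{R/8<|x|<R/4\}$ is bounded from below as the center varies in a compact set. Hence we can fix $\tau$ so large that, for all $r\le R/16$, the last term in \eqref{eq:key} is at most half of the left side. Restricting the integral to $|x|<6r$ then gives $m(6r)\le C\,m(3r)$, which is the first assertion. Together with \eqref{eq:sob} it gives a reverse H\"older inequality with exponent $3$ for $\rho$ on small balls. A weight satisfying such an inequality is locally a Muckenhoupt $A_p$ weight for some $p<\infty$ \cite{CoFe}, and the second assertion follows.


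\subsection*{Proof of Lemma \ref{carleman}}

In this section $\lesssim$ denotes an inequality up to an absolute constant, and $\|\cdot\|$ denotes the norm, or operator norm, in $L^2(\R\times\Sph^2)$.

\emph{Step 1. Passage to the cylinder.} Write $x=e^s\omega$ and $u=|x|^{\tau-1/2}f(s,\omega)$. Then $|x|^{5/2-\tau}(-\Delta+z)u=Pf$ with
$$
P=-(\partial_s+\tau)^2+\Lambda^2+b\,,\qquad b=ze^{2s}\,,\qquad\Lambda^2=-\Delta_{\Sph^2}+\tfrac14\,.
$$
On spherical harmonics of degree $\ell$ the operator $\Lambda$ equals $\lambda_\ell=\ell+\frac12$. We introduce the following functions of $s$:
$$
T=(\tau^2+b)^{1/2}\,,\qquad\mu=(1+b/T)^{1/2}\,,\qquad M=T\mu\,.
$$
For $\tau\ge5$ we have $1\le\mu\le T/2$, and the logarithmic derivatives of $T$ and $\mu$ lie in $[0,1]$. Put $\V=|x|^2V$. Since $|x|^2U=\V+b^{3/4}$ and $b^{3/4}\le M$, it suffices to prove
\begin{equation}\label{eq:goal}
\int(\V+M)|f|^2\,ds\,d\omega\lesssim\int(\V+M)^{-1}|Pf|^2\,ds\,d\omega\,.
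\end{equation}

With $L=-\partial_s^2+\Lambda^2$, the assumption on $V$ gives
\begin{equation}\label{eq:BS}
\|\V^{1/2}L^{-1/2}\|\le1\,.
\end{equation}
We write kernels in terms of $\sigma=s-s'$ and the angle $\theta\in[0,\pi]$ between $\omega$ and $\omega'$. The kernel of $L^{-1}$ is the Newton kernel in the new variables,
$$
\Gamma=\frac{e^{-|\sigma|/2}}{4\pi\,|1-e^{-|\sigma|+i\theta}|}\gtrsim e^{-|\sigma|/2}\min\big\{1+|\sigma|^{-1},\theta^{-1}\big\}\,.
$$
By \eqref{eq:BS}, an operator $S$ whose kernel is at most $\Gamma$ in absolute value satisfies $\|\V^{1/2}S\V^{1/2}\|\le1$.

\emph{Step 2. An estimate without $\V$.} For an interval $I\subset\R$ let
$$
[f]_I^2=\int_{I\times\Sph^2}\frac\mu T\,\big(T^2|f|^2+|f'|^2\big)\,ds\,d\omega\,,\qquad f'=\partial_sf\,.
$$
We show that, for $\tau\ge\tau_0$ and compactly supported $f\in H^1$ with $Pf\in L^2$,
\begin{equation}\label{eq:L2}
[f]_\R\lesssim\|M^{-1/2}Pf\|\,.
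\end{equation}
Such an $f$ belongs to $H^2$. For a component of degree $\ell$ we have $Pf=-f''-2\tau f'+\Theta f$ with $\Theta=\lambda_\ell^2-\tau^2+b$. Integration by parts gives
$$
\|Pf\|^2=\int\Big(|f''|^2+2(\lambda_\ell^2+T^2)|f'|^2+\big(\Theta^2+4(\tau-1)b\big)|f|^2\Big)\,ds\,d\omega\,.
$$
Here $\Theta^2+\tau b\gtrsim T^2+bT=M^2$. Indeed, if $b\le\tau/4$, then $|\Theta|\ge\tau/4$ because $|\lambda_\ell-\tau|\ge\frac12$. If $\tau/4\le b\le2\tau^2$, then $M^2\lesssim\tau b$. If $b\ge2\tau^2$, then $\Theta\ge b/2$ and $M^2\lesssim b^{3/2}$. Summing over $\ell$, we obtain
\begin{equation}\label{eq:unweighted}
\|Tf'\|+\|Mf\|\lesssim\|Pf\|\,.
\end{equation}

We apply this to $\eta f$, where $\eta=(T^2+\delta bT)^{-1/4}$ and $0<\delta\le1$. Uniformly in $\delta$ we have $|\eta'|+|\eta''|\lesssim\eta$, and moreover
$$
\frac{|\eta'|}\eta\le\frac b{T^2}+\frac{\delta b/T}{1+\delta b/T}\le(\tau^{-1/2}+\delta^{1/2})\,\mu\,.
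$$
Consequently
$$
|P(\eta f)-\eta Pf|=|2\eta'(f'+\tau f)+\eta''f|\lesssim(\tau^{-1/2}+\delta^{1/2})\big(T|(\eta f)'|+M|\eta f|\big)\,.
$$
If $\delta$ is a small and $\tau_0$ a large absolute constant, this error is absorbed by the left side of \eqref{eq:unweighted}. Thus $\|T(\eta f)'\|+\|M\eta f\|\lesssim\|\eta Pf\|$. Since $\eta$ is comparable to $M^{-1/2}$ and $\mu\le T$, this implies \eqref{eq:L2}.

\emph{Step 3. Constant coefficients.} In this step $b>0$ is a constant, and so are $T$, $\mu$ and $M$. Put $\kappa_\ell=(\lambda_\ell^2+b)^{1/2}$. Let $G$ be the operator which acts on harmonics of degree $\ell$ as
$$
\big(\kappa_\ell^2-(\partial_s+\tau_\ell)^2\big)^{-1}\,,\qquad
\tau_\ell=\begin{cases}\tau+\mu&\text{if }\kappa_\ell<\tau\,,\\ \tau-\mu&\text{if }\kappa_\ell\ge\tau\,.\end{cases}
$$
It is an isomorphism from $H^{-1}$ to $H^1$. With $J=T+|\partial_s|$, we claim that
\begin{equation}\label{eq:frozen}
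\|JG\|\lesssim\mu^{-1}\,,\qquad\|JG\V^{1/2}\|\lesssim(T/\mu)^{1/2}\,,\qquad\|\V^{1/2}G\V^{1/2}\|\lesssim1\,.
\end{equation}
As $G$ is normal and $J\ge T$, the second bound also gives $\|\V^{1/2}G\|\lesssim M^{-1/2}$.

Let $\xi$ be dual to $s$ and put $d=\mu+|\xi|+|\kappa_\ell-\tau|$. The symbol of $G$ is $(\kappa_\ell-\tau_\ell-i\xi)^{-1}(\kappa_\ell+\tau_\ell+i\xi)^{-1}$. Since $2\mu\le T\le\kappa_\ell+\tau$, its absolute value is $\lesssim d^{-1}(|\xi|+\kappa_\ell+\tau)^{-1}$. So the symbol of $JG$ is $\lesssim d^{-1}$, which proves the first bound. We also note that
\begin{equation}\label{eq:elliptic}
|\xi|+\lambda_\ell\le2d\qquad\text{if }d\ge T\,.
\end{equation}

For the other two bounds we need two elementary facts. Let $Z_\ell=(2\pi)^{-1}\lambda_\ell\,\mathsf P_\ell(\cos\theta)$ be the kernel of the projection onto harmonics of degree $\ell$, where $\mathsf P_\ell$ is the Legendre polynomial. Then $|Z_\ell|\le\lambda_\ell$ and
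\begin{equation}\label{eq:facts}
\Big|\sum_{\ell\le n}Z_\ell\Big|\lesssim\frac{n+1}\theta\,,\qquad\qquad\sum_{\ell:\ a\le\kappa_\ell\le a+\nu}\frac{\lambda_\ell}{\kappa_\ell}\le\nu+1\quad(a\in\R,\ \nu>0)\,.
\end{equation}
By the Christoffel--Darboux formula, the first sum equals
$$
\frac{n+1}{4\pi}\,\frac{\mathsf P_n(\cos\theta)-\mathsf P_{n+1}(\cos\theta)}{1-\cos\theta}\,,
$$
and Laplace's formula $\mathsf P_n(\cos\theta)=\pi^{-1}\int_0^\pi(\cos\theta+i\sin\theta\cos\phi)^n\,d\phi$ shows that $|\mathsf P_n-\mathsf P_{n+1}|\le\theta$. The second fact follows from $\lambda_\ell/\kappa_\ell\le\kappa_{\ell+1}-\kappa_\ell\le1$, which holds by the convexity of $\lambda\mapsto(\lambda^2+b)^{1/2}$.

By \eqref{eq:elliptic} and a dyadic decomposition,
$$
d^{-2}\lesssim\frac1{\xi^2+\lambda_\ell^2}+\sum_\nu\frac{1_{\{|\kappa_\ell-\tau|\le\nu\}}}{\nu^2+\xi^2}\,,
$$
where $\nu$ runs through the numbers $\mu,2\mu,4\mu,\dots$ not exceeding $2T$. The first term is the symbol of $L^{-1}$. The term with index $\nu$ involves only consecutive degrees with $\kappa_\ell\le3T$. By \eqref{eq:facts} and $\nu\ge1$, its kernel satisfies
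$$
\frac{e^{-\nu|\sigma|}}{2\nu}\,\Big|\sum_{|\kappa_\ell-\tau|\le\nu}Z_\ell\Big|\lesssim\frac T\nu\,e^{-\nu|\sigma|}\min\{\nu,\theta^{-1}\}\lesssim\frac T\nu\,\Gamma\,.
$$
Therefore $\|JG\V^{1/2}\|^2\lesssim1+\sum_\nu T/\nu\lesssim T/\mu$, which is the second bound.

For the third bound we split $G$ into three ranges of $\ell$. Where $\kappa_\ell>2T$, the symbol is $\lesssim(\xi^2+\lambda_\ell^2)^{-1}$ by \eqref{eq:elliptic}, and \eqref{eq:BS} applies. In the other two ranges the kernel is $\sum_\ell c_\ell(\sigma)Z_\ell$, with
$$
c_\ell=-1_{\{\sigma>0\}}\,e^{-(\tau+\mu)\sigma}\,\frac{\sinh\kappa_\ell\sigma}{\kappa_\ell}\quad(\kappa_\ell<\tau)\,,\qquad
c_\ell=\frac{e^{-(\tau-\mu)\sigma-\kappa_\ell|\sigma|}}{2\kappa_\ell}\quad(\tau\le\kappa_\ell\le2T)\,.
$$
In the first of these, put $a=\tau$; this range is empty unless $T\le\sqrt2\,\tau$. In the second, let $a$ be the smallest $\kappa_\ell$; then $a\ge T/\sqrt2\ge\mu$, and so $|\tau-\mu|\le a-1$. In either range $c_\ell(\sigma)$ is monotone in $\ell$ for fixed $\sigma$, and
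$$
|c_\ell|\lesssim e^{-|\sigma|}\,T^{-1}\,,\qquad|c_\ell|\le e^{-|\sigma|}\,\kappa_\ell^{-1}\,e^{-|\kappa_\ell-a||\sigma|}\,.
$$
Summation by parts, with the first of these inequalities and the first fact in \eqref{eq:facts}, gives $|\sum c_\ell Z_\ell|\lesssim e^{-|\sigma|}\theta^{-1}$. The second inequality and the second fact give $|\sum c_\ell Z_\ell|\lesssim e^{-|\sigma|}(1+|\sigma|^{-1})$. So both kernels are $\lesssim\Gamma$, and \eqref{eq:frozen} is proved.

\emph{Step 4. Joining the shells.} Let $t(s)=\int_0^s\mu$. For $j\in\mathbb Z$ put $s_j=t^{-1}(j)$ and $I_j=t^{-1}([j-2,j+2])$. Each point lies in at most five of these intervals. We denote by $b_j,T_j,\mu_j,M_j$ the values at $s_j$, and by $G_j$ the operator of Step 3 for $b=b_j$. On $I_j$ we have $|s-s_j|\le2$, so $b$, $T$ and $\mu$ are comparable to their values at $s_j$. It follows that $|s-s_j|\lesssim\mu_j^{-1}$ and $|b-b_j|\lesssim b_j/\mu_j\le M_j$ on $I_j$.

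Composing translates of two fixed functions with $t$, we get $\chi_j,\tilde\chi_j\in C_c^\infty(I_j)$ with $\sum\chi_j=1$ and $\tilde\chi_j\chi_j=\chi_j$, whose derivatives of order $n\le2$ are $\lesssim\mu_j^n$. On each spherical harmonic,
$$
G_j^{-1}-P=b_j-b\mp2\mu_j(\partial_s+\tau)-\mu_j^2\,,
$$
with a sign depending only on $j$ and the degree. Hence, for every $\psi\in H^1$,
\begin{equation}\label{eq:errors}
\big\|G_j^{-1}(\chi_j\psi)-\chi_jP\psi\big\|+\big\|P(\tilde\chi_j\psi)-\tilde\chi_jG_j^{-1}\psi\big\|\lesssim M_j^{1/2}\,[\psi]_{I_j}\,.
\end{equation}

Let $A^2$ be the integral on the right side of \eqref{eq:goal}, which we may assume to be finite, and let $A_j^2$ be the same integral over $I_j\times\Sph^2$. We write
$$
Pf=\V^{1/2}F_1+M^{1/2}F_2\,,\qquad F_1=\frac{\V^{1/2}Pf}{\V+M}\,,\quad F_2=\frac{M^{1/2}Pf}{\V+M}\,,
$$
so that $|F_1|^2+|F_2|^2=(\V+M)^{-1}|Pf|^2$. The functions $f_j=G_j(\chi_jPf)$ belong to $H^1$, and only finitely many of them are non-zero. The bounds of Step 3 give
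\begin{equation}\label{eq:pieces}
[f_j]_{I_j}+\|\V^{1/2}f_j\|\lesssim A_j\,.
\end{equation}
By \eqref{eq:errors} and \eqref{eq:pieces}, the compactly supported function $\tilde f=\sum\tilde\chi_jf_j$ satisfies
$$
[\tilde f]_\R+\|M^{-1/2}P(\tilde f-f)\|\lesssim A\,.
$$
Applying \eqref{eq:L2} to $\tilde f-f$, we conclude that $\|M^{1/2}f\|\le[f]_\R\lesssim A$.

Finally, \eqref{eq:errors} shows that $\chi_jf=f_j+G_jr_j$ with $\|r_j\|\lesssim M_j^{1/2}[f]_{I_j}$. Since $\|\V^{1/2}G_j\|\lesssim M_j^{-1/2}$, we obtain
$$
\|\V^{1/2}\chi_jf\|\lesssim A_j+[f]_{I_j}\,.
$$
Squaring and summing over $j$ gives $\|\V^{1/2}f\|\lesssim A$. This proves \eqref{eq:goal} and hence the lemma.


\end{document}
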